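\documentclass[11pt]{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage[margin=2.8cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theo}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemm}[equation]{Lemma}
\newtheorem{coro}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{rema}[equation]{Remark}
\def\Q{{\bf Q}}\def\Z{{\bf Z}}\def\O{{\mathscr O}}\def\G{{\mathscr G}}
\def\L{{\mathscr L}}\def\H{{\mathscr H}}\def\A{{\mathscr A}}\def\N{{\mathscr N}}
\def\E{{\bf E}}\def\mv{{\mathscr M}^\varpi}\def\et{\text{\rm\'et}}
\def\Hom{{\rm Hom}}\def\Fil{{\rm Fil}}\def\JL{{\rm JL}}\def\LL{{\rm LL}}
\def\Res{{\rm Res}}\def\dR{{\rm dR}}\def\dlog{{\rm dlog}}
\def\acris{{\rm A}_{\rm cris}}\def\bcris{{\rm B}_{\rm cris}}
\begin{document}
\title[The Drinfeld tower over an arbitrary $p$-adic field]{$p$-adic \'etale cohomology of the Drinfeld tower: the case of an arbitrary base field}
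\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Let $F$ be any finite extension of $\Q_p$. We show that a Galois representation embeds in the supercuspidal part of the $p$-adic \'etale cohomology of the coverings of Drinfeld's half-plane, with a given type, if and only if it is potentially Barsotti--Tate of that type and embeds modulo a power of $p$ depending only on the type. Its multiplicity is dual to a unitary Banach representation of ${\rm GL}_2(F)$ which determines it. An example shows that the congruence condition cannot be dropped.
\end{abstract}
\maketitle
\tableofcontents

\section*{Introduction}
Let $F$ be an extension of $\Q_p$ of finite degree $d$, with uniformizer $\varpi$, completed algebraic closure $C$ and absolute Galois group $\G_F$. Our starting point is the following theorem of Colmez, Dospinescu and Nizio{\l} \cite[th.\,0.2]{CDN1}.

\begin{theo}\label{cdn}
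Suppose that $F=\Q_p$, and let $V$ be an absolutely irreducible representation of $\G_{\Q_p}$ of dimension $\geq2$. If $V$ is two-dimensional and de Rham, with weights $0,1$ and irreducible Weil--Deligne representation, its multiplicity in the $p$-adic \'etale $H^1$ of the Drinfeld tower is $\JL(V)\otimes\Pi(V)^*$. Otherwise it is $0$.
\end{theo}

Both halves of this statement rest, through \cite{DL}, on the $p$-adic Langlands correspondence $V\mapsto\Pi(V)$ for ${\rm GL}_2(\Q_p)$. We remove the hypothesis $F=\Q_p$, for all $p$ and at all levels of the tower. It turns out that:

$\bullet$ the representations which occur satisfy a condition of $p$-adic Hodge theory, which for $F=\Q_p$ is that of th.\,\ref{cdn};

$\bullet$ this condition is not sufficient in general, but becomes so when combined with one congruence, as in a modularity lifting theorem;

$\bullet$ the multiplicities still define a fully faithful correspondence.

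\subsection{The tower and its types}
We follow the conventions of \cite{CDN1}. Let $G={\rm GL}_2(F)$ and let $\check G$ be the unit group of the quaternion division algebra over $F$. The quotient $\mv_n$ of the $n$-th Drinfeld covering by $\varpi^\Z$ is a finite \'etale covering of the half-plane $\Omega$, defined over $F$. Write $H^1_{\et}(\mv_\infty,-)$ for the inductive limit of the $H^1_{\et}(\mv_{n,C},-)$. Coefficients are in a finite extension $L$ of $\Q_p$ which contains the conjugates of $F$, and which we enlarge when needed.

A {\it type} is an $L$-$(\varphi,\G_F)$-module $M$ of rank $2$ whose Weil--Deligne representation is absolutely irreducible, and such that $\varpi$ acts trivially on the associated representations $\LL(M)$ of $G$ and $\JL(M)$ of $\check G$. It has slope $\frac12$. Other central characters are reached by unramified twists \cite[\S\,5.1]{CDN1}. Put $Z[M]=\Hom_{\check G}(\JL(M),L\otimes_{\Q_p}Z)$ and, for a fixed stable lattice $\JL(M)^+$,
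$$H[M]=H^1_{\et}(\mv_\infty,\Q_p(1))[M],\qquad H^+[M]=\Hom_{\check G}\big(\JL(M)^+,H^1_{\et}(\mv_\infty,\O_L(1))\big).$$
A finite-dimensional $L$-representation $V$ of $\G_F$ is {\it of type $M$} if it is potentially crystalline, with all Hodge--Tate weights in $\{0,1\}$, and if $D_{\rm pst}(V)[1]\cong M^{\oplus r}$ for some $r$. Here $[1]$ multiplies $\varphi$ by $p$. The weights need not be distributed equally among the embeddings of $F$.

\subsection{The representations which occur and their multiplicities}
\begin{theo}\label{main}
To each type $M$ one can attach an integer $N(M)$, unchanged when $L$ is enlarged, such that the following holds for every absolutely irreducible $V$ of dimension $\geq 2$.

{\rm(i)} $V$ occurs in $H^1_{\et}(\mv_\infty,L(1))$ if and only if there is a type $M$ such that:

\quad{\rm(a)} $V$ is of type $M$;

\quad{\rm(b)} for some stable lattice $T\subset V$, the $\O_L[\G_F]$-module $T/p^{N(M)}$ embeds in $H^+[M]/p^{N(M)}$.

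{\rm(ii)} In that case,
$$\Hom_{\G_F}\big(V,H^1_{\et}(\mv_\infty,L(1))\big)=\JL(M)\otimes_L\Pi(V)^*,$$
where $\Pi(V)$ is a unitary Banach representation of $G$ which determines $V$. Its smooth vectors are dense, and are isomorphic to $\LL(M)^{\oplus r}$ with $2r=\dim V$.
\end{theo}

On the part of the cohomology where $\check G$ acts by characters, $\G_F$ acts through its abelianization \cite[th.\,1.7]{CDN1}. So th.\,\ref{main} follows from the next result, in which no irreducibility is assumed. Let $\mathscr S_M$ be the category of finite-dimensional representations which embed in $H[M]$.

\begin{theo}\label{main2}
{\rm(i)} $V$ belongs to $\mathscr S_M$ if and only if it satisfies {\rm(a)} and {\rm(b)}.

{\rm(ii)} $\mathscr S_M$ is stable under extensions in the category of representations of type $M$.

{\rm(iii)} There is an exact, fully faithful functor $V\mapsto\Pi(V)$ from $\mathscr S_M$ to unitary Banach representations of $G$, with $\Pi(V)^*=\Hom_{\G_F}(V,H[M])$. The smooth vectors of $\Pi(V)$ are dense and isomorphic to $\LL(M)^{\oplus r}$.
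\end{theo}

One would like (a) to imply (b), as it does for irreducible $V$ when $F=\Q_p$. This is false.

\begin{theo}\label{counter}
Let $p\geq5$, and let $M_0$ be a type for $\Q_p$ on which inertia acts absolutely irreducibly. Let $F$ be unramified, of sufficiently large degree $d\equiv4\bmod 6$, and let $M$ be the restriction of $M_0$ to $\G_F$. Then some absolutely irreducible representation of type $M$ does not occur in $H^1_{\et}(\mv_\infty,L(1))$.
\end{theo}

\begin{rema}
(i) For $F=\Q_p$, an absolutely irreducible representation of type $M$ has dimension $2$ (rem.\,\ref{qp}). Thus the vanishing in th.\,\ref{cdn} is recovered without the $p$-adic Langlands correspondence. By th.\,\ref{cdn}, our $\Pi(V)$ is then the usual one. For $F\neq\Q_p$, the integer $r$ is not bounded (rem.\,\ref{large}), and it matters that $N(M)$ does not depend on it.

(ii) For $F=\Q_p$, th.\,\ref{cdn} has been put in families in \cite{CDN3} and extended to all weights in \cite{Va}. For general $F$, the pro-\'etale cohomology and the locally analytic representations attached to it are studied in \cite{CDN1,Su,QS}, and \cite{CDN3} proves finite presentation and non-admissibility results modulo $p$. The multiplicity $\Pi(V)$ was proposed, for $V$ of dimension $2$, in \cite[rem.\,2.14]{CDN1}.

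(iii) We do not describe explicitly the finite modules which satisfy (b); prop.\,\ref{arcs} gives only a necessary condition. In particular, we do not decide whether (b) is automatic in dimension $2$. Nor do we claim that $\Pi(V)$ is admissible.
\end{rema}

\subsection{The proofs}
We use the computation of the Hyodo--Kato and pro-\'etale cohomologies in \cite{CDN1}, which is valid for all $F$.

The necessity of (a) is proved in \S\,\ref{s1}. We take schematic closures in the infinite-dimensional formal Picard group of a semistable model, and apply an argument of Tate.

The central result is th.\,\ref{rigid}. It says that the ``Hodge filtration'' given by the bounded differential forms is rigid, and it is proved by studying bounded forms on the product of the curve with itself. Approximate embeddings of filtered modules can therefore be corrected to true ones. In \S\,\ref{s4} we pass from a Galois congruence to such an approximate embedding, with bounds independent of $V$.

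Th.\,\ref{counter} is proved in \S\,\ref{s5}, by comparing tame inertia weights.

\section{Finite-dimensional subrepresentations}\label{s1}
\subsection{The special fibre}
Fix $n$ and put $X=\mv_n$. Let $\Delta$ be the Galois group of $X\to\Omega$, a finite quotient of $\check G$, and let $\Delta'$ be its derived group. Set $\varepsilon=\sum_{g\in\Delta'}(1-g)\in\Z[\Delta]$. This element kills the characters of $\Delta$. It acts by $|\Delta'|$ on the other irreducible representations, all of which are of the form $\JL(M)$.

By \cite[prop.\,A.1]{CDN1}, $X$ has a $G\times\Delta\times\G_F$-equivariant semistable model $\mathfrak X$ over the integers of a finite Galois extension $K$ of $F$. Let $e$ be the absolute ramification index of $K$. Let $\Sigma$ be the dual graph of the special fibre over $\bar k=\overline{\bf F}_p$. The components $Y_v$ are smooth and proper, and fall into finitely many $G$-orbits. Let $J_v$ be their Jacobians. By \cite[th.\,0.4]{CDN1}, there are isomorphisms, compatible with the Hyodo--Kato map,
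\begin{equation}\label{hk}
H^1_{\rm HK}(X)[M]=\breve M\widehat\otimes_L\LL(M)^*,\qquad H^1_\dR(X)[M]=M_\dR\otimes_L\LL(M)^*.
\end{equation}
Here $\breve M=\breve\Q_p\otimes M$, and $M_\dR$ is free of rank $2$ over $L\otimes F$.

The covering of $X$ by the tubes of the $Y_v$ gives an equivariant filtration of $H^1_{\rm HK}(X)$, with graded pieces
$$\Hom(H_1(\Sigma,\Z),\breve\Q_p),\qquad \prod\nolimits_vH^1_{\rm cris}(Y_v)[\tfrac1p],\qquad \Hom(H^1_c(\Sigma,\Z),\breve\Q_p)(-1).$$
It corresponds to the analogous filtration of $H^1_\dR$, whose last quotient is given by the residues along the annuli \cite{CI,CDN2}.

\begin{lemm}\label{graph}
{\rm(i)} $\varepsilon$ kills $H_1(\Sigma,\Z)$, $H^1_c(\Sigma,\Z)$ and $\prod_vJ_v(\bar k)[p^m]$.

{\rm(ii)} For each orbit $S$ of $\G_F\times\Delta$ on the vertices, $\big(\bigoplus_{v\in S}H^1_{\rm cris}(Y_v)[\frac1p]\big)[M]=\breve M\otimes_LE_S$ with $E_S$ of finite dimension, and $\LL(M)^*=\prod_SE_S$.
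\end{lemm}
\begin{proof}
By (\ref{hk}), $H^1_{\rm HK}(X)[M]$ is a product of copies of the simple module $\breve M$, which has slope $\frac12$. The outer graded pieces have slopes $0$ and $1$, so they have no $M$-part, and the $M$-part of the middle one has slope $\frac12$. Since $H_1(\Sigma,\Z)$, $H_c^1(\Sigma,\Z)$ and the Tate modules of the $J_v(\bar k)$ are torsion free, both assertions follow.
\end{proof}

\subsection{The formal Picard group}
Let $\O=\O_{\breve K}$, and let $\overline\O$ be its integral closure in $C$. For an artinian local $\O$-algebra $R$ with residue field $\bar k$, put
$$P(R)={\rm Ker}\big({\rm Pic}(\mathfrak X_R)\to{\rm Pic}(\mathfrak X_{\bar k})\big).$$
Extend $P$ to finite local $\O$-algebras by a projective limit, and then to $\overline\O$ by an inductive limit.

\begin{lemm}\label{closure}
Let $A\subset P(\overline\O)$ be a finite subgroup stable under the inertia group of $K$. There is a connected finite flat group scheme $\A$ over $\O$, with a monomorphism $\A\to P$ identifying $\A(\overline\O)$ with $A$. It is functorial in $A$, and inclusions give closed immersions.
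\end{lemm}
\begin{proof}
Let $\mathfrak t=H^1(\mathfrak X_{\bar k},\O)$. Since the $Y_v$ are proper, the functions on $\mathfrak X_R$ are locally constant. A small extension $R\to R/I$ therefore gives an exact sequence
$$0\to I\otimes\mathfrak t\to P(R)\to P(R/I)\to0.$$
Lift a $\bar k$-basis of $\mathfrak t$ to formal curves $\gamma_i\in P(\O[[x]])$ with $\gamma_i(0)=0$. By induction on the length of $R$, the map $(x_i)\mapsto\sum\gamma_i(x_i)$ is a bijection from finitely supported families in $\mathfrak m_R$ onto $P(R)$. So a point with values in a finite local $\O$-algebra has coordinates $x_i$, which tend to $0$. It is defined over a subalgebra exactly when this subalgebra contains all the $x_i$.

Let $B$ be the $\O$-algebra of functions $A\to\overline\O$ generated by the $x_i$. It is local, finite and flat. The $x_i$ are Galois equivariant and separate the points of $A$, so the generic fibre of ${\rm Spec}\,B$ is $A$. By flatness, $B\otimes B$ is a ring of functions on $A\times A$. The sum of the two tautological points of $P(B\otimes B)$ has coordinates $(a,a')\mapsto x_i(a+a')$, so these functions lie in $B\otimes B$. The same applies to the inverse, and $B$ is a Hopf algebra. Finally, $B$ is the smallest ring of definition of the tautological point, which gives the functoriality.
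\end{proof}

\begin{lemm}\label{kummer}
The Kummer map $P(\overline\O)[p^m]\to H^1_{\et}(X_C,\mu_{p^m})$ is injective. Its image contains $\varepsilon^2c$ for every class $c$ with finite Galois orbit.
\end{lemm}
\begin{proof}
Rigidify the torsor $c$ at a point of each connected component. It then descends uniquely, on every large affinoid, to one finite extension $K'$ of $\breve K$. So it is given by a line bundle $\mathscr E$ on $X_{K'}$ with a trivialization of $\mathscr E^{p^m}$.

The class groups of the local rings of $\mathfrak X_{\O_{K'}}$ are generated by vertical divisors. Hence, locally on the model, $\mathscr E$ has a generator $s$, and $s^{p^m}=a\,x^ju$. Here $a\in K'^*$, $u$ is a unit of the model, and $x$ is a coordinate at a node ($j=0$ away from the nodes). The classes of the $j$ modulo $p^m$ form a harmonic cochain, that is, an element of $\Hom(H^1_c(\Sigma,\Z),\Z/p^m)$. For the class $\varepsilon c$ they vanish, by lemma \ref{graph}.

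When they vanish, adjoin to $K'$ a $p^m$-th root of a uniformizer. The sections $s$ with $|s^{p^m}|\leq1$ then form a line bundle on the model, killed by $p^m$. This construction inverts the Kummer map, which is therefore injective. Finally, ${\rm Pic}(\mathfrak X_{\bar k})[p^m]$ embeds in $\prod J_v(\bar k)[p^m]$, so a second application of $\varepsilon$ brings us into $P$.
\end{proof}

\begin{coro}\label{unram}
There is an integer $a$ with the following property, for all $m$ and $j$. Let $A\subset H^1_{\et}(X_C,\mu_{p^m})^{\oplus j}$ be a finite $\G_F$-stable subgroup on which $\varepsilon=|\Delta'|$. Then $p^a$ kills every subquotient of $A$ with trivial Galois action.
\end{coro}
\begin{proof}
By the two lemmas, $|\Delta'|^2A$ has a connected finite flat model over $\O$, and so do its subquotients. The $\O$-points of such a model $\A$ are killed by $p^e$. Indeed they inject into $\A(\O/\mathfrak m^{e+1})$, and the kernel of $\A(\O/\mathfrak m^{i+1})\to\A(\O/\mathfrak m^i)$ is killed by $p$ for $i\geq1$.
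\end{proof}

\subsection{Necessity of the Hodge-theoretic condition}
\begin{theo}\label{nec}
Every finite-dimensional subrepresentation $V$ of $H[M]$ is of type $M$.
\end{theo}
\begin{proof}
Let $W$ be the smallest subspace of $H^1_{\et}(X_C,\Q_p(1))$ such that $V\subset W[M]$. It is finite-dimensional and stable under $\G_F\times\Delta$, and $\varepsilon=|\Delta'|$ on it. Let $T$ be its intersection with the integral cohomology. As $W/T$ is divisible, lemma \ref{kummer} embeds it in $P(\overline\O)$. Let $\A_m$ be the model of $p^{-m}T/T$ given by lemma \ref{closure}.

We argue as in \cite[prop.\,12]{Ta}. Multiplication by $p$ gives maps $\A_{m+2}/\A_{m+1}\to\A_{m+1}/\A_m$ which are generic isomorphisms. The affine algebras form an increasing sequence of orders in one \'etale algebra, so these maps are isomorphisms for $m\geq m_0$. The $\A_{m_0+m}/\A_{m_0}$ then form a connected $p$-divisible group $\H$ with $V_p\H=W$, on which ${\rm W}_F\times\Delta$ acts semilinearly. Thus $W$ is crystalline over $K$, with weights in $\{0,1\}$.

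Multiplication by $p^{m_0}$ defines an equivariant map $\H\to P$ whose kernel is killed by $p^{m_0}$. The kernel of $P_{\bar k}\to\prod_v\widehat J_v$ is $\Hom(H_1(\Sigma,\Z),\widehat{\bf G}_m)$, which is killed by $\varepsilon$. So the kernel of $\H_{\bar k}\to\prod_v\widehat J_v$ is killed by $p^{m_0}|\Delta'|$. On rational Dieudonn\'e modules we obtain an equivariant injection
$$\breve\Q_p\otimes D_{\rm pst}(W)[1]\hookrightarrow\prod\nolimits_vH^1_{\rm cris}(Y_v)[\tfrac1p].$$
By lemma \ref{graph}\,(ii), $W[M]$ is of type $M$, and hence so is $V$.
\end{proof}

\section{Bounded differential forms and multiplicities}\label{s2}
We fix $M$, and $n$ such that $\JL(M)$ factors through $\Delta$. We write $A\ll B$ if $A\leq cB$ for a constant $c$ depending only on $M$ and on the norms fixed below. These constants come from linear estimates on fixed spaces, so they are unaffected by extension of $L$.

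\subsection{Representations of type $M$}
Let $X^+=(\bcris^+\otimes M)^{\varphi=p}$. This is a Banach space, and $\theta$ identifies it with a closed subspace of $C\otimes_FM_\dR$. A {\it pair} $(E,\L)$ consists of a finite-dimensional $L$-space $E$ and an $L\otimes F$-submodule $\L\subset M_\dR\otimes_LE$. Put
$$Q=(M_\dR\otimes E)/\L,\qquad V(E,\L)={\rm Ker}\big(X^+\otimes_LE\to C\otimes_FQ\big).$$
Call the pair {\it admissible} if
\begin{equation}\label{wa}
\dim_L\big(\L\cap(M_\dR\otimes E')\big)\leq d\dim_LE'\quad\text{for all subspaces $E'\subset E$,}
\end{equation}
with equality for $E'=E$. This is weak admissibility of $M\otimes E$. By \cite{CF}, $(E,\L)\mapsto V=V(E,\L)$ is an equivalence from admissible pairs to representations of type $M$. For such a pair, $X^+\otimes E\to C\otimes Q$ is onto, $\theta(V)$ spans $C\otimes\L$, and $\Hom_{\G_F}(V,X^+)=E^*$.

\begin{rema}\label{qp}
Let $d=1$ and $\dim E=r$. In ${\bf P}^{2r-1}$, the linear space ${\bf P}(\L)$ of dimension $r-1$ meets the Segre variety ${\bf P}^1\times{\bf P}^{r-1}$. So, after enlarging $L$, there is a line $E'$ for which (\ref{wa}) is an equality. Hence $V$ has a subrepresentation of dimension $2$.
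\end{rema}

\begin{lemm}\label{nonadm}
If {\rm(\ref{wa})} fails, then $V(E,\L)$ is infinite-dimensional, and it has a finite-dimensional subrepresentation with a nonzero trivial quotient.
\end{lemm}
\begin{proof}
Take $E'$ minimal among the subspaces violating (\ref{wa}). Choose submodules $\L'\subset\L''$ of $\L\cap(M_\dR\otimes E')$, of dimensions $d\dim E'$ and $d\dim E'+1$. Then $(E',\L')$ is admissible, and $V(E',\L'')$ is an extension of $C\otimes_F(\L''/\L')$ by $V(E',\L')$. Take the inverse image of $\L''/\L'$.
\end{proof}

\subsection{Bounded forms}
\begin{lemm}\label{compact}
Let a group $\Lambda$ act by continuous linear maps on a Fr\'echet space $Z$ whose closed bounded sets are compact. Let $\nu,\nu'$ be continuous seminorms, and put $\|z\|=\sup_g\nu(gz)$ and $\|z\|'=\sup_g\nu'(gz)$. Suppose that $\{\|z\|\leq1\}$ is bounded, and that $\|z\|'\neq0$ whenever $0<\|z\|<\infty$. Then $\|\ \|$ and $\|\ \|'$ are equivalent on $\{\|z\|<\infty\}$.
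\end{lemm}
\begin{proof}
One inequality holds because $\nu'$ is bounded on the unit ball. Suppose the other fails. After scaling and translating, we find $z_i$ in the unit ball with $\nu(z_i)$ bounded below and $\|z_i\|'\to0$. A limit point $z$ of this sequence satisfies $0<\|z\|\leq1$ and $\|z\|'=0$.
\end{proof}

Choose a $G$-invariant family of lattices in the $E_S$, and a norm on $M_\dR$ for which its components at the embeddings of $F$ are orthogonal. Let:

$\bullet$ $\pi=\LL(M)=\bigoplus_SE_S^*$, and $\widehat\pi$ its completion, made of the families tending to $0$;

$\bullet$ $\E=\widehat\pi^*\subset\prod_SE_S$, the space of bounded families;

$\bullet$ $U\subset X$, the affinoid lying over a ball of the Bruhat--Tits tree around the standard vertex. We take the radius so large that the affinoid over the ball of radius one less has the same geometric connected components as $X$.

Fix a ${\rm GL}_2(\O_F)$-invariant Banach norm $|\ |_U$ on $\Omega^1(U)$. For $\omega\in\Omega^1[M]:=\Omega^1(X)[M]$, put $\|\omega\|=\sup_g|g\omega|_U$. This is finite exactly when $\omega$ is $G$-bounded, and the unit ball is compact for the Fr\'echet topology.

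A $G$-bounded form with zero class vanishes. Indeed $d$ is a closed embedding of $\O(X)[M]$, so the form is the differential of a bounded function, and bounded functions are locally constant \cite[rem.\,A.2]{CDN1}. By lemma \ref{compact}, the class map identifies the $G$-bounded forms, with an equivalent norm, with a subspace
$$\Fil\subset M_\dR\otimes\E.$$
The class map is a homeomorphism on the compact balls, so $\Fil$ is weakly closed. Let $\Fil^\perp\subset M_\dR^*\otimes\widehat\pi$ be its orthogonal. The dual of $\Fil^\perp$ is ${\bf T}=(M_\dR\otimes\E)/\Fil$.

By \cite[cor.\,2.1, prop.\,2.12]{CDN1}, $\dlog$ identifies $H^1_{\text{pro\'et}}(X_C,\Q_p(1))[M]$ with the closed subspace of $C\widehat\otimes_F\Omega^1[M]$ of forms whose class lies in $\prod_SX^+\otimes E_S$. The subspace $H[M]$ consists of the $G$-bounded ones. By the open mapping theorem, the norm defined by $H^+[M]$ is equivalent to $\|\dlog\,c\|$. Using an orthogonal basis of $C$ over $F$, we see that it is also equivalent to the supremum norm of the class of $c$ in $\prod_SX^+\otimes E_S$.

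\subsection{The representation $\Pi(V)$}
For a pair $(E,\L)$, define
$$\partial:\Hom_L(E,\E)\to\Hom_{L\otimes F}(\L,{\bf T}),\qquad\partial\lambda=(1\otimes\lambda)|_\L\bmod\Fil.$$
This is the dual of the map $\partial^t:\L\otimes_{L\otimes F}\Fil^\perp\to E\otimes_L\widehat\pi$ which contracts $M_\dR$ with $M_\dR^*$ and applies ${\rm Tr}_{F/\Q_p}$. If $V=V(E,\L)$ is of type $M$, let $\Pi(V)$ be the quotient of $E\otimes\widehat\pi$ by the closure of the image of $\partial^t$. It is a unitary Banach representation of $G$ in which $E\otimes\pi$ has dense image. Write $\lambda_*:V\to X^+\otimes\E$ for the map induced by $\lambda$.

\begin{prop}\label{mult}
{\rm(i)} For every finite-dimensional $E'\subset\E$, we have $\dim\big(\Fil\cap(M_\dR\otimes E')\big)\leq d\dim E'$.

{\rm(ii)} If $V$ is of type $M$, then $\Hom_{\G_F}(V,H[M])={\rm Ker}\,\partial=\Pi(V)^*$.

{\rm(iii)} For such a $V$, the following are equivalent: $V\in\mathscr S_M$; ${\rm Ker}\,\partial$ contains an injective map; the elements of ${\rm Ker}\,\partial$ have no common kernel; $E\otimes\pi\to\Pi(V)$ is injective.
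\end{prop}
\begin{proof}
The description of $H[M]$ shows that it contains $V(E',\Fil\cap(M_\dR\otimes E'))$. So (i) follows from th.\,\ref{nec} and lemma \ref{nonadm}.

Since $\Hom_{\G_F}(V,X^+)=E^*$, every equivariant map $V\to H[M]$ is some $\lambda_*$. Since $\theta(V)$ spans $C\otimes\L$, the map $\lambda_*$ lands in $H[M]$ exactly when $\partial\lambda=0$. This is (ii).

If $\partial\lambda=0$, then (i), applied to $\lambda(E)$, forces equality in (\ref{wa}) for $E'={\rm Ker}\,\lambda$. Hence $\lambda$ is injective if and only if $\lambda_*$ is. The kernel of $E\otimes\pi\to\Pi(V)$ is $E''\otimes\pi$, where $E''$ is the common kernel of the $\lambda$. Suppose it is zero, and choose a basis $e_j$ of $E$ and independent vectors $\xi_i\in\pi$. The Hahn--Banach theorem gives $\lambda\in\Pi(V)^*$ with $\lambda(e_j\otimes\xi_i)=\delta_{ij}$, and this $\lambda$ is injective.
\end{proof}

\section{Rigidity of the Hodge filtration}\label{s3}
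\subsection{The orthogonal of the bounded forms}
Let $\check M=M^*[1]$, so that $\JL(\check M)$ is dual to $\JL(M)$. When we multiply an element of an $M$-part by an element of an $\check M$-part, we contract these two representations; the product is then $\Delta$-invariant.

Forms $\omega\in\Omega^1[M]$ and $\omega'\in\Omega^1[\check M]$ have no residues, by lemma \ref{graph}. So $\omega$ has a primitive $\int\omega$ on the annulus attached to an edge $a$ of $\Sigma$, and $\Res_a(\omega'\int\omega)$ is independent of its choice. By \cite{Co,CI}, Poincar\'e duality on the $Y_v$, for $v\in S$, is given up to sign by
\begin{equation}\label{index}
\langle\omega,\omega'\rangle_S=\sum_{v\in S}\ \sum_{a\text{ leaving }v}\Res_a\big(\omega'\textstyle\int\omega\big)\in L\otimes F.
\end{equation}
This identifies $H^1_\dR(X)[\check M]$ with $M_\dR^*\otimes\prod_SE_S^*$, a space which contains $\Fil^\perp$.

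Let $\Gamma\subset{\rm SL}_2(F)$ be discrete, cocompact and torsion free. The $M$- and $\check M$-parts of $H^1_\dR(\Gamma\backslash X)$ are the $\Gamma$-invariants of those of $H^1_\dR(X)$, because $H^0_\dR(X)$ has no such part. The cup product between them is the sum of the pairings (\ref{index}) over $S$ modulo $\Gamma$.

\begin{lemm}\label{perp}
Every $x\in\Fil^\perp$ is the class of a $G$-bounded form $\omega'\in\Omega^1[\check M]$, and $g\omega'\to0$ when $g\to\infty$ in $G/\varpi^\Z$. Conversely, the class of a form with this property lies in $\Fil^\perp$.
\end{lemm}
\begin{proof}
The series $x_\Gamma=\sum_{\gamma\in\Gamma}\gamma x$ converges in each component, and $\|x_\Gamma\|\leq\|x\|$. It is a class on the proper curve $\Gamma\backslash X$ which is orthogonal to the holomorphic forms. So it is the class of a holomorphic form, and this form is $G$-bounded on $X$. Let $\Gamma$ run through a decreasing sequence of such groups with trivial intersection. Then $x_\Gamma\to x$ weakly. The classes of $G$-bounded forms are weakly closed, so $x$ is the class of such a form $\omega'$. As $gx\to0$ weakly, we get $g\omega'\to0$.

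Conversely, let $\omega$ be $G$-bounded, and sum (\ref{index}) over a large finite set of orbits $S$. The interior edges cancel, and the boundary terms tend to $0$.
\end{proof}

\subsection{The fundamental inequality}
Let ${\rm ct}:\Fil\otimes_{L\otimes F}\Fil^\perp\to\E\otimes_L\widehat\pi$ be the contraction of $M_\dR$ with $M_\dR^*$, followed by ${\rm Tr}_{F/\Q_p}$. Tensor products of normed spaces carry the usual norm, for which a tensor product of isometric embeddings is isometric.

\begin{theo}\label{rigid}
There is a constant $c_0\geq1$ such that $\|\Xi\|\leq c_0\|{\rm ct}(\Xi)\|$ for all $\Xi\in\Fil\otimes_{L\otimes F}\Fil^\perp$.
\end{theo}

We need the following case of the uniqueness theorem of Amice--V\'elu and Vishik (compare \cite{Te2}).

\begin{lemm}\label{quad}
Let $h(z)\,dz^2$ be a $G$-bounded quadratic differential on $\Omega$. If the residues of $h\,dz$, $zh\,dz$ and $z^2h\,dz$ vanish along every edge of the tree, then $h=0$.
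\end{lemm}
\begin{proof}
Consider the edges at distance $m$ from the standard vertex; ${\rm GL}_2(\O_F)$ permutes them transitively. On the annulus $|\varpi|^{m+1}<|z|<|\varpi|^m$, write $h=\sum c_jz^j$. Since $c_{-1}=c_{-2}=c_{-3}=0$, the principal part $\sum_{j<0}c_jz^jdz^2$ is regular at $\infty$. Subtracting from $h\,dz^2$ its principal parts along all these edges leaves a quadratic differential on ${\bf P}^1$, which is zero. Boundedness gives $|c_j|=O(|\varpi|^{-m(j+2)})$. So each principal part is $O(|\varpi|^{2m})$ on the affinoid over the standard vertex. Now let $m\to\infty$.
\end{proof}

\begin{proof}[Proof of th.\,\ref{rigid}]
Let $Z=\Omega^1[M]\widehat\otimes_{L\otimes F}\Omega^1[\check M]$. It is a closed subspace of $L\otimes H^0(X\times_FX,\Omega^1\boxtimes\Omega^1)$, stable under $G\times G$, whose elements are invariant under the diagonal action of $\Delta$. The restriction $\Xi|_{\rm diag}$ of $\Xi\in Z$ to the diagonal is thus a quadratic differential on $\Omega$.

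Choose a point inside an edge $a_0$ of the tree, which is not the image of a vertex of $\Sigma$. Let $\Sigma^+$ be the set of vertices of $\Sigma$ lying over one side of this point. Finitely many edges leave $\Sigma^+$. Define a continuous linear form $R:Z\to L$ by
$$R(\omega\otimes\omega')={\rm Tr}_{F/\Q_p}\sum_{a\text{ leaving }\Sigma^+}\Res_a\big(\omega'\textstyle\int\omega\big).$$

$\bullet$ {\it If $\Xi\in Z$ is $G\times G$-bounded and $R$ kills all its translates, then $\Xi=0$.} An element $\xi\in\mathfrak{sl}_2(F)$ acts on forms by the Lie derivative $\omega\mapsto d(\iota_\xi\omega)$ along a polynomial vector field of degree $\leq2$. Differentiating the relation $R((\exp t\xi,1)\Xi)=0$ with respect to $t\in\Q_p$ gives
$$|\Delta|\ {\rm Tr}_{F/\Q_p}\Res_{a_0}\big(\iota_\xi(\Xi|_{\rm diag})\big)=0.$$
The residue is $F$-linear in $\xi$, so it vanishes before taking the trace. Translating diagonally, we get the same along every edge. By lemma \ref{quad}, $\Xi|_{\rm diag}=0$.

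This applies to all translates of $\Xi$. So $\Xi$ vanishes at $(x,gx)$ for all $x\in X(C)$ and $g\in G$. The orbit $Gx$ has an accumulation point in each connected component of $X_C$, since $G$ permutes the components transitively. Hence $\Xi=0$.

$\bullet$ We can now apply lemma \ref{compact} to $G\times G$ acting on $Z$, with $\nu$ a norm on $U\times U$ and $\nu'=|R|$. By lemma \ref{perp}, an element $\Xi=\sum_i\omega_i\otimes\omega_i'$ of $\Fil\otimes\Fil^\perp$ is a $G\times G$-bounded element of $Z$. Its tensor norm is the supremum of the norms of the $(S,S')$-components of its class, and these depend continuously on $\Xi\in Z$. We obtain
$$\|\Xi\|\ll\sup\nolimits_{g,g'}\big|R((g,g')\Xi)\big|.$$

$\bullet$ The $\omega_i$ are bounded and the $\omega_i'$ tend to $0$ at infinity. Summing (\ref{index}) over larger and larger finite parts of $\Sigma^+$ therefore gives
$$R(\Xi)=\sum_{S\subset\Sigma^+}{\rm Tr}_{F/\Q_p}\sum_i\langle\omega_i,\omega'_i\rangle_S.$$
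The term of index $S$ is the trace of the component of ${\rm ct}(\Xi)$ in $E_S\otimes E_S^*$. By the ultrametric inequality, $|R(\Xi)|\leq\|{\rm ct}(\Xi)\|$. The right-hand side is invariant under $G\times G$, and the theorem follows.
\end{proof}

\subsection{Correcting an approximate embedding}
\begin{prop}\label{lift}
Let $(E,\L)$ be a pair and $\lambda:E\to\E$ an injective map. Give $E$ the norm induced by $\lambda$, and suppose that $\|\partial\lambda\|<c_0^{-1}$. Then $\partial^t$ is a closed embedding, $\partial$ is onto, and ${\rm Ker}\,\partial$ contains an injective map.
\end{prop}
\begin{proof}
Using an orthogonal basis of $\L$, choose an $L\otimes F$-linear map $\omega:\L\to\Fil$ such that $\eta=\|\omega-(1\otimes\lambda)|_\L\|$ is less than $c_0^{-1}$. Then $\omega$ is an isometry. For $x\in\L\otimes\Fil^\perp$, th.\,\ref{rigid} gives
$$\|x\|=\|(\omega\otimes1)x\|\leq c_0\|{\rm ct}((\omega\otimes1)x)\|\leq c_0\max\big(\|\partial^tx\|,\eta\|x\|\big).$$
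Hence $\|x\|\leq c_0\|\partial^tx\|$. By the Hahn--Banach theorem, $\partial$ is onto, and $\partial\lambda=\partial\mu$ for some $\mu$ with $\|\mu\|\leq c_0\|\partial\lambda\|<1$. The map $\lambda-\mu$ is injective and lies in ${\rm Ker}\,\partial$.
\end{proof}

\begin{rema}\label{large}
Thus occurrence in $H[M]$ is an open condition on $\L$. Let $V_0\subset H[M]$ be two-dimensional, with weights $0,1$ at each embedding; Shimura curves provide such representations \cite[\S\,5.2]{CDN1}. For each embedding $\sigma$, choose a basis $m_\sigma,m'_\sigma$ of the $\sigma$-component of $M_\dR$, with $m_\sigma$ on the Hodge line of $V_0$. Given endomorphisms $A_\sigma$ of $E=L^r$, put $\L_\sigma=\{m_\sigma\otimes x+m'_\sigma\otimes A_\sigma x:x\in E\}$. This pair is admissible, and its admissible subpairs are the subspaces stable under all the $A_\sigma$. It occurs in $H[M]$ when the $A_\sigma$ are small, and it can be chosen absolutely irreducible as soon as $d\geq2$.
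\end{rema}

\subsection{Smooth vectors and full faithfulness}
\begin{lemm}\label{h1}
Let $G'$ be a principal congruence subgroup of ${\rm SL}_2(\O_F)$. Every continuous cocycle $G'\to\Fil^\perp$ is a coboundary.
\end{lemm}
\begin{proof}
Regard the cocycle as a family of forms $\omega_g\in\Omega^1[\check M]$. The action of $G'$ on $\Omega^1(U)[\check M]$ is continuous for the operator norm, and so is its action on the extension defined by the cocycle. Both are therefore locally analytic, and we get a cocycle $c$ of the Lie algebra $L\otimes_{\Q_p}\mathfrak{sl}_2(F)=\prod_\sigma\mathfrak{sl}_2(L)$.

Work in the $\sigma$-component of the forms. The factors of index different from $\sigma$ are perfect and act trivially, so $c$ kills them. The remaining factor acts by Lie derivatives ${\rm L}_\xi$ along $\xi=D,zD,z^2D$, where $D=d/dz$. As in \cite[\S\,4]{CDN1}, we use the identity
\begin{equation}\label{lie}
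\alpha={\rm L}_{zD}\alpha-z\,{\rm L}_D\alpha.
\end{equation}
After subtracting the coboundary of $c(zD)-z\,c(D)$, we may assume that $c(zD)=z\,c(D)$. The relation $[D,zD]=D$ then gives $c(D)=0$. Next, $[D,z^2D]=2zD$ shows that $c(z^2D)=b\,dz$ with $b$ locally constant, and $b=0$ because we are in the $\check M$-part.

By (\ref{lie}), no nonzero form is fixed by an open subgroup. It follows that there is a unique form $\omega$ on $U$ with $\omega_g=g\omega-\omega$ for all $g\in G'$. Letting $U$ grow, we get $\omega\in\Omega^1[\check M]$.

It remains to see that $\omega$ tends to $0$ at infinity. Let $B'$ be the upper triangular subgroup of $G'$. By (\ref{lie}) and the logarithm series, $|\alpha|_U\leq c'\sup_{b\in B'}|b\alpha-\alpha|_U$ for some constant $c'$. By the Cartan decomposition, each $gG'g^{-1}$ contains a ${\rm GL}_2(\O_F)$-conjugate of $B'$. Hence
$$|g\omega|_U\leq c'\sup\nolimits_{h\in G'}|g\omega_h|_U.$$
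The $\omega_h$ form a compact subset of $\Fil^\perp$, so the right-hand side tends to $0$ when $g\to\infty$. We conclude by lemma \ref{perp}.
\end{proof}

\begin{proof}[Proof of th.\,\ref{main2}\,{\rm(ii)} and {\rm(iii)}]
If $V\in\mathscr S_M$, prop.\,\ref{mult} and \ref{lift} show that $\partial$ is onto, and give an exact sequence of Banach spaces
$$0\to\L\otimes_{L\otimes F}\Fil^\perp\to E\otimes\widehat\pi\to\Pi(V)\to0.$$
Let $0\to V_1\to V\to V_2\to0$ be an exact sequence of representations of type $M$, with $V_1,V_2\in\mathscr S_M$. By the snake lemma, the three spaces ${\rm Ker}\,\partial$ form a short exact sequence. With prop.\,\ref{mult}, this shows that $V\in\mathscr S_M$ and that $\Pi$ is exact.

By lemma \ref{h1}, a smooth vector of $\Pi(V)$ lifts to a smooth vector of $E\otimes\widehat\pi$. The space $\widehat\pi$ lies in the dual of the contragredient of $\pi$, so its smooth vectors are reduced to $\pi$, by admissibility. The smooth vectors of $\Pi(V)$ are therefore $E\otimes\pi$.

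A continuous $G$-map $\Pi(V_1)\to\Pi(V_2)$ is thus induced by a unique linear map $u:E_1\to E_2$. Choose an injective $\lambda\in\Pi(V_2)^*$. Then $\lambda u\in\Pi(V_1)^*$, so $\lambda u$ carries $\L_1$ into $\Fil\cap(M_\dR\otimes\lambda E_2)$. This last space is $\lambda\L_2$, by prop.\,\ref{mult}\,(i). Hence $u$ is a morphism of pairs.
\end{proof}

\section{Lifting a congruence}\label{s4}
If $V\subset H[M]$, then (a) holds by th.\,\ref{nec}, and (b) holds with $T=V\cap H^+[M]$. We now prove the converse, which completes the proof of th.\,\ref{main2}. Let $V=V(E,\L)$ be of type $M$, normed by a stable lattice $T$. We stress that the constants implied by $\ll$ depend neither on $V$ nor on $T$.

\subsection{Uniform comparison of lattices}
Fix $\G_F$-invariant norms on $X^+$ and on its analogue $\check X^+$ for $\check M$.

\begin{lemm}\label{unif}
There is a lattice in $E$ whose norm has the following properties.

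{\rm(i)} The inclusions $V\subset X^+\otimes E$ and $V^*(1)\subset\check X^+\otimes E^*$ change norms by factors bounded above and below.

{\rm(ii)} For the surjections $X^+\otimes E\to C\otimes_FQ$ and $C\otimes_{\Q_p}V\to C\otimes_F\L$, each $x$ in the target has a preimage of norm $\ll\|x\|$.
\end{lemm}
\begin{proof}
All representations of type $M$ are crystalline over $K$. So $T=T_p\H$ for a $p$-divisible group $\H$ over $\O_K$ \cite[th.\,0.3]{Ki}, which has an action of $\O_L$ and a descent datum by Tate's theorem. Let ${\bf D}\subset M^{\G_K}\otimes E$ be the covariant Dieudonn\'e module of its special fibre. It is stable under $\O_L$, the Witt vectors, $\varphi$ and ${\rm Gal}(K/F)$. By absolute irreducibility, these operators generate an open subring of ${\rm End}_L(M^{\G_K})$. So, up to a bounded power of $p$, $\bf D$ is the tensor product of a fixed lattice of $M^{\G_K}$ with some lattice of $E$. We take this lattice.

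Let $\N$ be the value on $\acris$ of the Dieudonn\'e crystal of $\H$. If $p^j\geq e$, the $j$-th Frobenius is an isogeny from $\H$ modulo $p$ to a constant group. So $\N$ and $\acris\otimes{\bf D}$ agree up to $p^j$. We then use three standard facts (\cite[\S\,6]{Fa}, \cite[\S\S\,4--5]{SW}).

$\bullet$ The quotient $(V\cap\N)/T$ is killed by $2$. Applied to $\H$ and its dual, this gives (i).

$\bullet$ The subgroup $T_p\H(\O_C/p)\subset\N^{\varphi=p}$ of the universal cover of $\H$ maps onto the kernel of $\H(\O_C)\to\H(\O_C/p)$. The logarithm of this kernel contains $p^2\O_C\otimes{\rm Lie}\,\H$.

$\bullet$ The cokernel of the Hodge--Tate map $\O_C\otimes T\to\O_C\otimes\omega_{\H^\vee}$ is killed by $p^2$.

The last two give (ii), since $\O_C\otimes\N$ is an extension of $\O_C\otimes{\rm Lie}\,\H$ by $\O_C\otimes\omega_{\H^\vee}$.
\end{proof}

\subsection{Almost invariant vectors}
For $y$ in a Banach representation of $\G_F$, put ${\rm osc}(y)=\sup_\sigma\|\sigma y-y\|$.

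\begin{lemm}\label{almost}
{\rm(i)} For $y\in X^+\otimes E$, we have $\|y\|\ll{\rm osc}(y)$.

{\rm(ii)} There is a linear map $\phi\mapsto\lambda_\phi$ from $\Hom_L(V,X^+)$ to $E^*$, with $\|\lambda_\phi\|\ll\|\phi\|$ and $\|\phi-(\lambda_\phi)_*\|\ll{\rm osc}(\phi)$.
\end{lemm}
\begin{proof}
Let $Y$ be a Banach representation with $H^1(\G_F,Y)$ finite-dimensional. The coboundaries are then closed, so the distance from $y$ to $Y^{\G_F}$ is at most a constant times ${\rm osc}(y)$. The same constant works for a finite sum of copies of $Y$. By Tate's computation of the cohomology of $C(i)$, this applies to the following two spaces.

The first is $X^+$, an extension of a finite sum of copies of $C$ by a finite-dimensional representation. It has no invariants, which gives (i).

The second is $Y=(t^{-1}\bcris^+\otimes{\rm End}\,M)^{\varphi=1}$. It is an extension of $C(-1)\otimes W$ by $W$, where $W=({\rm End}\,M)^{\varphi=1}$ has finite image, and $Y^{\G_F}=L$. Since $\bcris\otimes V=\bcris\otimes M\otimes E$, the $\bcris$-linear extension of $\phi$ is an element $\widetilde\phi$ of $Y\otimes E^*$. It is computed from $t^{-1}$ times the inclusion $V^*(1)\subset\check X^+\otimes E^*$, so $\|\widetilde\phi\|\ll\|\phi\|$ by lemma \ref{unif}. Conversely, $\phi$ is the restriction of $\widetilde\phi$ to $V\subset X^+\otimes E$, and $X^+$ is closed in $(t^{-1}\bcris^+\otimes M)^{\varphi=p}$. So $\|\phi\|\ll\|\widetilde\phi\|$. To get (ii), let $\lambda_\phi$ be the image of $\widetilde\phi$ under a fixed continuous projection $Y\to L$.
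\end{proof}

\subsection{Proof of th.\,\ref{main2}\,(i)}
Suppose given an equivariant injection $T/p^N\to H^+[M]/p^N$, and put $\delta=|p|^N$. Lift it to an $\O_L$-linear map $f:T\to H^+[M]$. Then $f$ is an isometry and ${\rm osc}(f)\leq\delta$.

Each $\xi\in\widehat\pi$ defines a map $H[M]\to X^+$. Applying lemma \ref{almost} to the composites of these maps with $f$, we obtain $\lambda:E\to\E$ with
$$\|\lambda\|\ll1,\qquad\|f-\lambda_*\|\ll\delta.$$
The classes of the elements of $f(T)$ are orthogonal to $\Fil^\perp$. So lemma \ref{unif}\,(ii) gives $\|\partial\lambda\|\ll\delta$. We claim that
\begin{equation}\label{below}
1\ll\eta:=\max(\|\lambda x\|,\delta)\qquad\text{for every $x\in E$ of norm $1$.}
\end{equation}
Granting this, $\lambda$ is uniformly bounded below once $N$ is large. If $N$ is larger still, in terms of $M$ only, then $\lambda$ satisfies the hypothesis of prop.\,\ref{lift}, and $V\in\mathscr S_M$ by prop.\,\ref{mult}.

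To prove (\ref{below}), we construct from $x$ a torsion class which is Galois invariant modulo $f(T)$, and apply cor.\,\ref{unram}.

\smallskip
$\bullet$ {\it A cocycle with values in $T$.} Let $\eta'$ be the norm of the map $M_\dR\otimes x\to Q$. By lemma \ref{unif}\,(ii), each $y\in X^+\otimes x$ is at distance $\ll\eta'\|y\|$ from $V$. As $V$ is finite-dimensional and $X^+$ is not, some nonzero such $y$ is orthogonal to $V$. Hence $1\ll\eta'$.

So there is an $m\in M_\dR$ with $\|m\|\leq1$, such that the image of $m\otimes x$ in $Q$ has norm $\gg1$. Lift this image to $y\in X^+\otimes E$ with $\|y\|\ll1$. Then $\sigma y-y\in V$ for all $\sigma\in\G_F$, and $\theta y=m\otimes x+l$ with $l\in C\otimes\L$. Since $\|\partial\lambda\|\ll\delta$, there is a form $\omega\in C\otimes\Fil$ with $\|\omega\|\ll1$ and $\|\theta(\lambda y)-[\omega]\|\ll\eta$.

\smallskip
$\bullet$ {\it A torsion class.} For a vertex $s$ of the tree, let $U_s$ be the corresponding translate of $U$. A class in $H^1_{\et}(X_C,\mu_{p^k})$ is the same as a family of classes on the $U_{s,C}$ which agree on $U_s\cap U_{s'}$ for adjacent $s,s'$. This follows from the Mayer--Vietoris sequence, adding one vertex at a time, because all these affinoids have the same connected components as $X_C$.

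As $\dlog$ is a closed embedding, there is a $G\times\G_F$-invariant family of continuous seminorms $\nu_s$ on $C\widehat\otimes\Omega^1[M]$ such that a pro-\'etale class $c$ has norm at most $\nu_s(\dlog\,c)$ on $U_s$. By the open mapping theorem and translation, for each $s$ there is a form $\omega_s$ with class $\theta(\lambda y)-[\omega]$, such that $\nu_{s'}(\omega_s)\ll\eta$ for $s'$ equal or adjacent to $s$. We do not require $\omega_s$ to be $G$-bounded.

The class of $\omega+\omega_s$ is $\theta(\lambda y)$. So $\omega+\omega_s=\dlog\,c_s$ for a pro-\'etale class $c_s$. On $U_s$, the class $c_s$ has norm $\ll1$, and the classes
$$c_s-c_{s'}\quad(s'\text{ adjacent to }s),\qquad\sigma c_s-c_s-f(\sigma y-y)\quad(\sigma\in\G_F)$$
have norm $\ll\eta$. For the second, note that $\sigma\omega-\omega-\dlog f(\sigma y-y)$ is a $G$-bounded form whose class has norm $\ll\eta$, so that the form itself has norm $\ll\eta$.

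Multiply $m$, $y$ and the $c_s$ by a fixed power of $p$, so that $\sigma y-y\in T$ and each $c_s$ is integral on $U_s$. We may assume $\eta$ small. There is then an integer $k$ with $1\leq k\leq N$ and $|p|^k\ll\eta$, such that the $c_s$ glue modulo $p^k$ to a class
$$c\in\Hom_{\check G}\big(\JL(M)^+,H^1_{\et}(X_C,\O_L/p^k(1))\big),\qquad\sigma c-c=f(\sigma y-y).$$

$\bullet$ {\it Conclusion.} The group above contains $H^+[M]/p^k$. The subgroup generated by $c$ and $f(T/p^k)$ is finite and Galois stable, and its quotient by $f(T/p^k)$ has trivial action. By cor.\,\ref{unram}, $p^ac=f(v)$ for some $v\in T$. Put $y'=p^ay-v$. As $f$ is injective and equivariant modulo $p^k$, we get $\sigma y'-y'\in p^kT$ for all $\sigma$. Hence $\|y'\|\ll\eta$, by lemma \ref{almost}\,(i). But $y'$ has the same image in $C\otimes Q$ as $p^am\otimes x$, and this image has norm $\gg1$. This proves (\ref{below}).\qed

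\section{Representations of type $M$ which do not occur}\label{s5}
In this section $p\geq5$, $F$ is unramified and $\varpi=p$.

\subsection{A constraint modulo $p$}
Identify the characters of the inertia group $I_F$ with values in $\bar k^*$ with $\Z_{(p)}/\Z\subset{\bf R}/\Z$, by letting $\beta$ correspond to $\sigma\mapsto\sigma(p^\beta)/p^\beta$. The {\it exponents} of a representation over a finite field $\kappa\subset\bar k$ are the elements attached to the constituents of its restriction to $I_F$.

\begin{prop}\label{arcs}
Let $\overline V$ be an absolutely irreducible constituent of a finite subrepresentation of $H^1_{\et}(\mv_{n,C},\kappa(1))$. Then the exponents of $\overline V$ lie in the union of two arcs of length $\frac1{p-1}$.
\end{prop}
\begin{proof}
We may enlarge $\kappa$. The group in question is the cohomology of $\Omega_C$ with coefficients in the local system attached to $\kappa[\Delta]$. Irreducible representations of $\Delta$ over $\kappa$ factor through level $1$, and the $H^0$ of the corresponding local systems are finite. By d\'evissage, we may therefore assume that $n=1$, and that $\overline V$ is a constituent of a finite subrepresentation $A$ of the $\bar\rho$-isotypic part, for one irreducible $\bar\rho$.

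If $\bar\rho$ is a character, then so is $\overline V$ \cite[th.\,1.7]{CDN1}. Otherwise $\bar\rho$ is the reduction of $\JL(M_1)$, where inertia acts on $M_1$ by two tame characters $\theta_1,\theta_2$. The order of $\Delta$ is now prime to $p$, and $K/F$ can be taken tamely ramified (see \cite{Te1}). By lemmas \ref{graph}--\ref{kummer}, $A$ has a connected finite flat model over $\O$ with a descent datum. On its special fibre, each $\sigma\in I_F$ satisfies $(\sigma-\theta_1(\sigma))(\sigma-\theta_2(\sigma))=0$, because this holds on the $\bar\rho$-part of $\kappa\otimes\prod_vJ_v[p]$. These properties pass to subquotients. So it suffices to treat a model $\A$ of a character $\chi:I_F\to\kappa^*$.

By \cite{Ra}, $\A$ has equations $x_j^p=\delta_jx_{j+1}$ with $0\leq v_p(\delta_j)\leq1$, where $x_j$ generates the eigenspace of $\kappa^*$ for the character $u\mapsto u^{p^j}$. Let $z$ be a nonzero point. The equations show that $b=v_p(x_0(z))$ lies in $[0,\frac1{p-1}]$. It lies in $\Z_{(p)}$, because $K/F$ is tame.

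On the special fibre, $I_F$ multiplies the coordinate $x_j$ by a character $u_j$, and $\chi/u_0$ has exponent $b$. If $\delta_{j-1}$ is not a unit, then $x_j$ is nonzero in the cotangent space, so $u_j\in\{\theta_1^{p^j},\theta_2^{p^j}\}$. This happens for some $j$, since $\A$ is connected. If $\delta_{j-1}$ is a unit, then $u_j=u_{j-1}^p$. Hence $u_0\in\{\theta_1,\theta_2\}$, which gives the result.
\end{proof}

\subsection{An induced representation}
Let $F'/\Q_p$ be unramified of degree $3$. Let $\chi$ be a character of $\G_{F'}$ modulo $p$, of exponent $\beta=\frac{2p+4}{p^3-1}$. The points $\beta,p\beta,p^2\beta$ cut ${\bf R}/\Z$ into arcs of lengths
$$\frac{2p^2+2p-4}{p^3-1},\qquad\frac{2p^2-4p+2}{p^3-1},\qquad\frac{p^3-4p^2+2p+1}{p^3-1},$$
all greater than $\frac1{p-1}$ for $p\geq5$. Put $\overline V={\rm Ind}_{F'}^{\Q_p}\chi$. If $3\nmid d$, the restriction of $\overline V$ to $\G_F$ is absolutely irreducible and violates the conclusion of prop.\,\ref{arcs}.

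\begin{lemm}\label{induced}
There is a potentially Barsotti--Tate representation $V_1$ of $\G_{\Q_p}$, over some field $L_0$, whose reduction has $\overline V$ as a constituent, and such that $D_{\rm pst}(V_1)[1]=M_0\otimes L_0^3$. Here $\G_{\Q_p}$ acts on the first factor only, and Frobenius is $\varphi\otimes w$ with $w$ a cyclic permutation matrix.
\end{lemm}
\begin{proof}
We use the theorem of Gee and Kisin \cite[th.\,A]{GK}. For $p>2$ and $\bar r:\G_{F'}\to{\rm GL}_2(\bar k)$, it gives integers $\mu_s(\bar r)\geq0$, indexed by the Serre weights $s$, with the following property. For each inertial type $\tau$, the special fibre of the ring of potentially Barsotti--Tate lifts of type $\tau$ has multiplicity $\sum_s[\overline{\sigma(\tau)}:s]\,\mu_s(\bar r)$, where $\sigma(\tau)$ is the representation of ${\rm GL}_2(\O_{F'})$ defined in \cite{He}.

Let $\tau$ be the inertial type of $M_0$. As it is irreducible, $\sigma(\tau)$ is induced from a subgroup of the product of the centre and the pro-$p$ Iwahori subgroup. So its reduction contains every Serre weight with the right central character.

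Let $\psi$ be the determinant of a two-dimensional representation of type $M_0$, and let $\widetilde\chi$ be the Teichm\"uller lift of $\chi$. Then $\widetilde\chi\oplus\widetilde\chi^{-1}\psi$ is potentially Barsotti--Tate, and its inertial type has the same determinant as $\tau$. So its reduction $\bar r$ has $\mu_s(\bar r)>0$ for some $s$ with this central character. Hence $\bar r$ has a lift $V'$ of inertial type $\tau$. After a twist by a unitary unramified character, which does not change the exponent of $\chi$, the lift $V'$ is of type $M_0|_{\G_{F'}}$. Take $V_1={\rm Ind}_{F'}^{\Q_p}V'$.
\end{proof}

The restriction of $V_1$ to $\G_F$ fails to be of type $M$ only because $w^d\neq1$. We now repair its Frobenius without changing its reduction.

\subsection{Perturbation of Frobenius}
Consider a finite free $\acris$-module $\N$, with a closed submodule $\N^1\supset\Fil^1\acris\cdot\N$ and a semilinear map $\varphi$, such that $\varphi_1=\varphi/p$ carries $\N^1$ onto a generating subset of $\N$. Put $T(\N)={\rm Ker}(1-\varphi_1:\N^1\to\N)$. The Dieudonn\'e crystal of a $p$-divisible group gives an example, and $T(\N)$ is then its Tate module \cite[th.\,7]{Fa}.

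\begin{lemm}\label{window}
The map $1-\varphi_1$ is onto. Hence $T(\N)/p$ depends only on $\varphi_1$ modulo $p$.
\end{lemm}
\begin{proof}
It suffices to work modulo $p$. There $\varphi_1$ kills $\Fil^p\acris\cdot\N$, so we may work over $\acris/(p,\Fil^p)$, which is a quotient of $\O_C^\flat$. Choose $x_i\in\N^1$ such that the $\varphi_1(x_i)$ form a basis of $\N$. Looking for a preimage of the form $\sum c_ix_i$ leads to equations $c_j^p-\sum_ia_{ij}c_i=u_j$. They define a nonzero finite free $\O_C^\flat$-algebra, so they have a solution.
\end{proof}

\begin{proof}[Proof of th.\,\ref{counter}]
Assume that $\sqrt p\in L_0$, and choose a Galois stable lattice $\Lambda\subset\breve M_0$ with $\varphi\Lambda=\sqrt p\,\Lambda$. Let $\N_1$ be the Dieudonn\'e module over $\acris$ attached to a stable lattice of $V_1$, and put
$$\N=(\acris\otimes\Lambda)\oplus\N_1\ \subset\ \bcris^+\otimes M_0\otimes L_0^4.$$
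Choose $k$ such that $(g-1)\N\subset p\N$ for all $g\in1+p^k{\rm M}_4(\O_{L_0})$. Nothing so far depends on $F$.

Extend the coefficients to a field $L\supset F$. Let $\epsilon_j\in\O_F\otimes\O_L$, for $j\in\Z/d$, be the primitive idempotents, numbered so that $\varphi(\epsilon_j)=\epsilon_{j+1}$. They are fixed by $\G_F$. For signs $s_j=\pm1$ with sum $0$, define a Frobenius on $M\otimes L^4$ by
$$\varphi(\epsilon_jm\otimes x)=\epsilon_{j+1}\varphi(m)\otimes a_jx,\qquad a_j={\rm diag}(p^{s_j/2},w).$$
Keep the filtration on $\N_1$. On $\epsilon_j(\acris\otimes\Lambda)$, let $\N^1$ be the whole module if $s_j=1$, and its product with $\Fil^1\acris$ if $s_j=-1$. Then lemma \ref{window} applies, and $T(\N)$ is a lattice in the direct sum of $V_1|_{\G_F}$ and a two-dimensional representation of type $M$.

Now replace each $a_j$ by $g_ja_j$, with $g_j\in1+p^k{\rm M}_4(\O_{L_0})$. By lemma \ref{window}, the $\O_L[\G_F]$-module $T(\N)/p$ does not change. Put
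$$h_j=s_0+\dots+s_j,\qquad b_j=a_j\cdots a_0={\rm diag}(p^{h_j/2},w^{j+1}).$$
The new $(\varphi,\G_F)$-module is isomorphic to $M^{\oplus4}$ as soon as the product
$$(g_{d-1}a_{d-1})\cdots(g_0a_0)={\rm diag}(1,w)\cdot(b_{d-1}^{-1}g_{d-1}b_{d-1})\cdots(b_0^{-1}g_0b_0)$$
equals $1$. We have used that $d\equiv1\bmod 3$.

The two opposite unipotent radicals of block type $(1,3)$ generate ${\rm SL}_4(L_0)$. Write ${\rm diag}(1,w)^{-1}=u_\ell\cdots u_1$, with each $u_i$ in one of them. There is an integer $h$ such that $b_ju_ib_j^{-1}\equiv1\bmod p^k$ whenever $h_j=h$ and $u_i$ is upper triangular, or $h_j=-h$ and $u_i$ is lower triangular. If $d$ is even and large, we can choose the signs so that $h_j$ takes the required values at indices $j_1<\dots<j_\ell$, and returns to $0$. Put $g_{j_i}=b_{j_i}u_ib_{j_i}^{-1}$, and $g_j=1$ for the other indices. The product is then $1$.

The new $T(\N)[\frac1p]$ is thus of the form $V(L^4,\L)$, with $\dim\L=4d$. It is finite-dimensional, so it is of type $M$ by lemma \ref{nonadm}. One of its absolutely irreducible constituents $V$, again of type $M$, has $\overline V|_{\G_F}$ in its reduction. If $V$ occurred in the tower, the reduction of its intersection with the integral cohomology would contradict prop.\,\ref{arcs}.
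\end{proof}

\end{document}
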